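# Deterministic Small Separator Decompositions Below the Log-Squared Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Distributed algorithms for vertex cover reconfiguration and for near-optimal approximation often begin by deleting an $\varepsilon$ fraction of the network, so that the rest falls into clusters of diameter $O(\log n/\varepsilon)$. With randomness, this takes $O(\log n/\varepsilon)$ rounds in the LOCAL model. The fastest known deterministic algorithms take $\tilde O(\log^2 n)$ rounds, even for constant $\varepsilon$ and constant degree.

We break this barrier. On every graph, we deterministically compute such a decomposition with an $\varepsilon$ fraction of the edges deleted in $\tilde O(\log^{9/5}n/\varepsilon)$ rounds. Deleting an $\varepsilon$ fraction of the nodes instead costs a further factor $\log^{2/5}\Delta$, where $\Delta$ is the maximum degree. For fixed $\varepsilon$, this gives deterministic $\tilde O(\log^{9/5}n)$-round approximation schemes for maximum cut on all graphs, and for vertex cover and independent set on bounded degree graphs. It also speeds up the computation of batch reconfiguration schedules.

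## 1 Introduction

Suppose that a large network has to watch all its links with few monitors, or to move its monitors without ever leaving a link unwatched. Both tasks become much easier once the network is cut into pieces of small diameter. A few machines are set aside as monitors for the whole process, and each remaining piece plans its own part by brute force.

Censor-Hillel, Maus, Romem-Peled and Tonoyan [CMRT21] call this a *small separator decomposition* and base most of their reconfiguration algorithms on it. The same object underlies the general approximation schemes of the LOCAL model [GKM17, CL23]. In these applications, the decomposition dominates the runtime. This leads to the question: *how fast can a network be cut into low-diameter pieces without randomness?*

**The log-squared barrier.** Randomized algorithms need $O(\log n/\varepsilon)$ rounds to delete an $\varepsilon$ fraction in expectation [LS93, MPX13]. The deterministic bound in [CMRT21, Theorem D.3] is $\operatorname{poly}\log(n)/\varepsilon$. For constant $\varepsilon$, it has since dropped to $\tilde O(\log^2 n)$ [GGHIR23, GG24].

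Both of these algorithms thin out a set of candidate cluster centers by a factor $\operatorname{poly}(n)$. This amounts to $\log n$ successive halvings, and each halving communicates over distance $\log n$. To our knowledge, no deterministic $O(\log^{2-\Omega(1)}n)$-round algorithm was known, even for graphs of bounded degree.

### 1.1 Our Contribution

We keep the $\log n$ successive halvings, but arrange that their communication distances do not add up. Throughout, $\varepsilon\in(0,1/2]$, and $\tilde O$ hides factors polynomial in $\log\log n$ and $\log(1/\varepsilon)$.

**Theorem 1.1 (Small Separator Decomposition).** *There is a deterministic LOCAL algorithm that, on any $n$-node graph $G=(V,E)$ of maximum degree at most $\Delta\ge2$, computes a set $S$ of at most $\varepsilon|V|$ nodes such that every component of $G-S$ has diameter $O(\log n/\varepsilon)$. Its round complexity is*
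$$O\!\left(\frac{\log(1/\varepsilon)}{\varepsilon}\cdot\log^{9/5}n\cdot\log^{2/5}\Delta\cdot\log\log n\right).$$

For the classic edge version, the dependence on the degree disappears.

**Theorem 1.2 (Low-Diameter Decomposition).** *There is a deterministic $\tilde O(\log^{9/5}n/\varepsilon)$-round LOCAL algorithm that partitions any $n$-node graph into clusters of strong diameter $O(\log n/\varepsilon)$, with at most $\varepsilon|E|$ edges between clusters.*

**Approximation and reconfiguration.** The two theorems have the following consequences.

**Corollary 1.3.** *There are deterministic LOCAL algorithms that compute*

1. *a $(1-\varepsilon)$-approximate maximum cut of any graph in $\tilde O(\log^{9/5}n/\varepsilon)$ rounds;*
2. *a $(1+\varepsilon)$-approximate minimum vertex cover in $\tilde O(\log^{9/5}n\cdot\log^{2/5}\Delta/\varepsilon)$ rounds;*
3. *a $(1-\varepsilon)$-approximate maximum independent set in $\tilde O(\log^{9/5}n/\varepsilon)$ rounds, if the arboricity is bounded by a constant.*

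**Corollary 1.4.** *Fix $\varepsilon,\lambda,c$ and $\gamma\in[1,2]$. Let $G$ be a connected graph with vertex covers $\alpha,\beta$ such that $G[\alpha\oplus\beta]$ has arboricity at most $\lambda$. Suppose that every induced subgraph of $G$ has a monotone $t$-batch $(\gamma,c)$-approximation schedule. Then a $(2t+2)$-batch $(\gamma+\varepsilon,c)$-approximation schedule can be computed deterministically in $\tilde O(\log^{9/5}n)$ rounds.*

**Techniques.** We start from a fractional decomposition, in which every node lies in about $n^2$ candidate clusters of radius $R=O(\log n/\varepsilon)$, and we round it. There are three main ideas, described here for constant $\varepsilon$ and $\Delta$.

* *Concentrated clusters.* The candidates can be chosen so that every distance function fluctuates by only about $\sqrt{\log n}$ on each of them. A random walk through $h$ overlapping candidates then travels a distance of only $O(\sqrt h\,R)$.
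* *Short dependency chains.* We eliminate candidates by a process in which each one consults only a sample of its neighbors. We choose the samples so that *every* chain of $h$ consultations travels distance $O(\sqrt h\,R)$. This speeds up the process by a factor $\sqrt h$.
* *Seed lists.* Bad events whose probability is a small enough inverse polynomial *per participant* can be avoided deterministically after one exchange of information. We use this to make the samples reliable. We use it again to let the survivors of the elimination, which may be unevenly spread, select an evenly spread subfamily.

**Limitations.** Theorem 1.1 improves polynomially on $\log^2n$ only for $\Delta\le 2^{\log^{1/2-\Omega(1)}n}$. Our algorithms use unbounded messages and local computation, and we do not obtain a faster network decomposition. Whether $\tilde O(\log n)$ rounds suffice remains open.

### 1.2 Related Work

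Network decompositions were introduced in [AGLP89] and first computed in deterministic polylogarithmic time by Rozhoň and Ghaffari [RG20]. The closest earlier results are those of Ghaffari, Grunau, Haeupler, Ilchi and Rozhoň [GGHIR23], who cluster half of the nodes in $\tilde O(\log^2n)$ rounds, and of Ghaffari and Grunau [GG24], who build a whole network decomposition in that time.

The log-squared barrier has been broken for maximal independent set [GG24] and for matching (see [Mat26] for recent progress). Those algorithms avoid the decompositions studied here. On planar graphs, $O(\log^*n)$ rounds suffice for constant $\varepsilon$ [CHW08].

On the negative side, approximation schemes for vertex cover need $\Omega(\log n)$ rounds on bounded degree graphs [GS14]. Chang and Li [CL23] prove $\Omega(\log n/\varepsilon)$ lower bounds for several packing and covering problems, and nearly match them with randomized algorithms.

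Our proofs adapt several known tools. The seed lists build on Linial's cover-free families [Lin92] and on the union bound over all inputs of [CKP19]. The elimination process combines Kuhn's defective coloring [Kuh09] with the ruling set algorithm of [AGLP89]. The last stage is local rounding [GK21, FGGKR23]. The analysis uses Herbst's argument (see [Led01]) and Davies' exponential tilting [Dav87]. Related square-root savings appear in the Carne–Varopoulos bound [Car85] and in spherical cubes [KORW08].

**Roadmap.** Section 2 fixes notation, and Section 3 constructs the fractional decomposition. Section 4 derives Theorem 1.1 from a thinning lemma, which is proved in Section 5. Section 6 proves Theorem 1.2 and the corollaries.

## 2 Problem Statement, Definitions, and Notation

**The LOCAL model.** Nodes have unique $O(\log n)$-bit identifiers and exchange messages with their neighbors in synchronous rounds. Message sizes and local computation are unrestricted. The nodes know $\varepsilon$, an upper bound $n$ on $\nu:=|V|$, and an upper bound $\Delta\in[2,n]$ on the degree. The graph may be disconnected.

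We write $d$ for the distance in $G$, $B_r(A)$ for the set of nodes within distance $r$ of $A$, and $\partial A=B_1(A)\setminus A$. The *weak* diameter of $A$ is measured in $G$, and the *strong* diameter in $G[A]$. A function $F:V\to\mathbb R$ is *Lipschitz* if it changes by at most $1$ along every edge. The logarithm $\log$ has base $2$.

Sequential *ball growing* [Awe85, LS93] splits any graph into parts of strong diameter $O(\log n/\varepsilon)$ by deleting an $\varepsilon$ fraction of its nodes, or of its edges.

**Parameters.** In Sections 3–5 we assume that $n$ exceeds a large constant and that $1/n\le\varepsilon\le1/200$. This is no loss: we may rescale $\varepsilon$ by a constant, and for $\varepsilon<1/n$ the empty separator works. Put
$$k=\ln n,\quad R=\Big\lceil\frac{\ln 2n}{\varepsilon}\Big\rceil,\quad p=\frac{\ln(\Delta^2+1)}{\varepsilon},\quad L=\sqrt{\frac{5pk}{\varepsilon}},\quad h=\big\lceil(k^2\log\Delta)^{1/5}\big\rceil .$$
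Both $h$ and $k/h$ are $\Omega(k^{2/5})$, and
$$k/h\le h^2,\qquad k\sqrt{(\log\Delta)/h}\le h^2.\tag{1}$$

**Definition 2.1 (Tile).** A *tile* $x$ consists of a unique name, an *owner* $o(x)\in V$, and a nonempty set $C_x\subseteq B_R(o(x))$ with the following properties.

1. *Small boundary:* $|\partial C_x|\le200\varepsilon|C_x|$.
2. *Concentration:* for every Lipschitz $F$ there is a real $a$ with $|a-F(o(x))|\le R$ and
$$\frac1{|C_x|}\sum_{v\in C_x}e^{\theta(F(v)-a)}\le5k\,e^{L^2\theta^2}\qquad\text{whenever }2p\theta^2\le1.\tag{2}$$

Different tiles may have the same set. A tile is simulated by its owner, and the distance between two tiles is the distance between their owners. Thus intersecting tiles are within distance $2R$. For a family $X$ of tiles, $c_X(v)$ is the number of tiles containing $v$, and $\operatorname{vol}(X)=\sum_{x\in X}|C_x|=\sum_vc_X(v)$.

**Configurations.** A *configuration* consists of the graph, its identifiers, and the current tiles, groups, samples and parameters of our algorithm. All of these will have polynomial size. We fix $N=n^{O(1)}$, with $N\ge n$, so that every configuration can be encoded by $N$ bits, all names lie in $\{1,\dots,N\}$, and all volumes are at most $N$.

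## 3 Fractional Decompositions into Tiles

The goal of this section is to cover most of the graph evenly by tiles.

**Lemma 3.1 (Fractional Decomposition).** *Let $K=2^{\lceil2\log n\rceil}$. In $O(R)$ rounds one can compute a family $X$ of tiles with $c_X(v)\le K$ for all $v$ and $\operatorname{vol}(X)\ge0.8K\nu$.*

The main step is the following existential statement.

**Lemma 3.2 (Concentrated Subsets).** *Every nonempty $U\subseteq V$ has a nonempty subset $C$ with $|B_2(C)\cap U|\le(1+12\varepsilon)|C|$ such that, for every Lipschitz $F$, the set $C$ satisfies (2) for some $a\in[\min_UF,\max_UF]$.*

*Proof.* For a probability vector $\rho$ on $U$, define
$$\|\rho\|_v=\Big(\sum_{u\in B_2(v)\cap U}\rho(u)^p\Big)^{1/p},\qquad J(\rho)=\sum_{v\in U}\|\rho\|_v+\frac\varepsilon k\sum_{u\in U}\rho(u)\ln\frac1{\rho(u)} .$$
Let $\rho$ minimize the continuous function $J$. Since $|B_2(v)|\le\Delta^2+1$, comparison with the uniform vector gives $J(\rho)\le e^\varepsilon+\varepsilon\le1+3\varepsilon$.

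**The minimizer is concentrated.** Fix a Lipschitz $F$ and $\theta>0$ with $2p\theta^2\le1$. Let $\psi(\theta)=\ln\mathbb E_\rho e^{\theta F}$ and $g=e^{\theta F-\psi(\theta)}$, so that $\rho g$ is a probability vector. For $v$ with $\|\rho\|_v>0$, let $\mathbb E_v$ be the expectation over $B_2(v)\cap U$ with weights proportional to $\rho^p$. Put $A=\sum_v\|\rho\|_v\,\mathbb E_vg$, summed over these $v$.

For small $|t|$, the vector $\rho\cdot(1+t(g-1))$ is a probability vector with the same support as $\rho$. The derivative of $J$ along this line vanishes at $t=0$, which gives
$$A+\frac\varepsilon k\sum_u\rho(u)g(u)\ln\frac1{\rho(u)}=J(\rho).\tag{3}$$
In particular, $A\le5/4$.

On $B_2(v)$, the values of $F$ lie in an interval of length $4$. Hoeffding's lemma and Jensen's inequality give $(\mathbb E_vg^p)^{1/p}\le e^{2p\theta^2}\,\mathbb E_vg$. Hence $\sum_v\|\rho g\|_v\le e^{2p\theta^2}A$. Combining this with $J(\rho)\le J(\rho g)$ and (3), we get
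$$\frac\varepsilon k\,\mathbb E_\rho[g\ln g]\le(e^{2p\theta^2}-1)A\le5p\theta^2 .$$

Now $\mathbb E_\rho[g\ln g]=\theta\psi'(\theta)-\psi(\theta)$, so $(\psi(\theta)/\theta)'\le L^2$. As $\theta\to0$, the ratio $\psi(\theta)/\theta$ tends to $a:=\mathbb E_\rho F$. Integrating, and repeating the argument for $-F$, gives
$$\mathbb E_\rho e^{\theta(F-a)}\le e^{L^2\theta^2}\qquad\text{whenever }2p\theta^2\le1.\tag{4}$$

**Choosing a level set.** Let $C^t=\{u\in U:\rho(u)>t\}$. Then $|C^t|\,dt$ is a probability measure on $(0,1)$, and
$$\int_0^1|B_2(C^t)\cap U|\,dt=\sum_{v\in U}\max_{B_2(v)\cap U}\rho\le J(\rho)\le1+3\varepsilon .$$
Under this measure, each of the following events has probability at most $1/4$:

* $|B_2(C^t)\cap U|>(1+12\varepsilon)|C^t|$, by Markov's inequality;
* $t<1/(4n)$, since $|C^t|\le n$;
* $t\ge1/(4n)$ and $t|C^t|<1/(5k)$, since $\int_{1/(4n)}^1dt/(5kt)\le1/4$.

Choose $t$ outside all three events and let $C=C^t$. Every $u\in C$ has $1/|C|\le5kt\le5k\rho(u)$, so (4) implies (2). ∎

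*Proof of Lemma 3.1.* For nodes $z,v$, let
$$w_z(v)=\max\{e^{-\varepsilon d(z,v)}-1/(2n),\,0\},\qquad W(v)=\sum_zw_z(v)\ge\tfrac12,\qquad\varphi_z(v)=w_z(v)/W(v).$$
For $u\in B_1(v)$ we have $w_z(u)\le w_z(v)+(e^\varepsilon-1)e^{-\varepsilon d(z,v)}$. Also, $\sum_ze^{-\varepsilon d(z,v)}\le W(v)+1/2\le2W(v)$. Therefore $\sum_z\max_{B_1(v)}w_z\le(1+3\varepsilon)W(v)$. In particular, $W$ changes by a factor of at most $1+3\varepsilon$ along an edge, and so $\sum_z\max_{B_1(v)}\varphi_z\le1+7\varepsilon$.

Node $z$ forms the sets $U_{z,i}=\{v:\varphi_z(v)\ge i/K\}\subseteq B_R(z)$ for $1\le i\le K$. Every node lies in at most $K$ of these sets, and in at least $K-n\ge(1-\varepsilon)K$ of them. It lies in at most $(1+7\varepsilon)K$ of the sets $B_1(U_{z,i})$.

Next, $z$ carves up each $U=U_{z,i}$. It applies Lemma 3.2 to what remains of $U$, outputs $C$, removes $B_2(C)$, and repeats. The output sets have total size at least $|U|/(1+12\varepsilon)$. Their neighborhoods $B_1(C)$ are disjoint subsets of $B_1(U)$.

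Over all $z$ and $i$, the output sets therefore have total size at least $(1-13\varepsilon)K\nu$ and total boundary at most $20\varepsilon K\nu$. Those with $|\partial C|>200\varepsilon|C|$ have total size at most $K\nu/10$, and we discard them. Each remaining set is a tile owned by the node that formed it. ∎

## 4 Distributed Computation of Small Separator Decompositions

This section proves Theorem 1.1. The central tool is the following lemma, which takes the square root of the multiplicity of a fractional decomposition. Its proof is in Section 5.

**Lemma 4.1 (Thinning).** *Let $s\ge1$ and $m$ be integers with $20h\le m\le3\log n$, and let $m'=\lceil m/2\rceil$. Let $X$ be a family of tiles with sizes in $(s/2,s]$ and $\operatorname{vol}(X)\le2^{m+1}\nu$. In $O(h^2R)$ rounds one can deterministically compute $X'\subseteq X$ with*
$$\sum_v\big|2^{-m'}c_{X'}(v)-2^{-m}c_X(v)\big|\le4\cdot2^{-h}\nu .$$

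Once $m<20h$, local rounding in the style of [FGGKR23] is fast enough. We include the short argument, which uses the following result.

**Fact 4.2 ([GK21]).** *Given a graph with $O(\log n)$-bit identifiers and nonnegative edge weights, and $\delta\in(0,1)$, one can deterministically color the nodes with $O(1/\delta)$ colors in $O(1/\delta+\log^*n)$ rounds, so that the monochromatic edges carry at most a $\delta$ fraction of the total weight.*

**Lemma 4.3 (Final Rounding).** *Let $X$ be a family of tiles, $m\le20h$ a nonnegative integer, $f=2^{-m}c_X$, and $V'=\{v:f(v)\le2\}$. Suppose that $\sum_Vf\le2\nu$ and $\sum_{V'}f\ge\nu/2$. In $O(h^2R)$ rounds one can deterministically compute $Y\subseteq X$ that covers at least $\nu/64$ nodes and has $\operatorname{vol}(Y)\le8\nu$.*

*Proof.* Let $b_{xy}=|C_x\cap C_y\cap V'|$. For $Y\subseteq X$ and $0<w\le1$, define
$$\Phi(Y,w)=w\sum_{x\in Y}\Big(|C_x\cap V'|-\frac{|C_x|}8\Big)-w^2\sum_{\{x,y\}\subseteq Y,\;x\ne y}b_{xy}.$$
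Writing $t_v=w\,c_Y(v)$, we have
$$\Phi=\sum_{v\in V'}\Big(t_v-\frac{t_v^2-wt_v}2\Big)-\frac18\sum_{v\in V}t_v\le\sum_{v\in V'}\frac{9-t_v^2}4 .$$
So $\Phi\ge0$ implies $w^2\sum b_{xy}\le\frac12\sum_{V'}t_v^2\le9\nu/2$.

Start with $Y=X$ and $w=2^{-m-3}$. Then $t_v\le1/4$ on $V'$, and $\Phi\ge\frac78\cdot\frac\nu{16}-\frac18\cdot\frac\nu4=\frac{3\nu}{128}$.

Keeping each tile independently with probability $1/2$ and doubling $w$ preserves $\Phi$ in expectation. To derandomize this step, apply Fact 4.2 to the intersection graph of $Y$ with weights $b_{xy}$, and omit the monochromatic pairs from $\Phi$. The color classes then fix their coins in turn by conditional expectations. Tiles of one color can act simultaneously because they share no term. The omitted terms cost at most $(2w)^2\delta\sum b_{xy}\le18\delta\nu$.

Take $\delta=1/(18\cdot128(m+3))$. After $m+3$ steps of $O(hR)$ rounds each, we reach $w=1$ with $\Phi\ge\nu/64$. For $w=1$ we have $\Phi\le|\bigcup_{x\in Y}C_x|-\operatorname{vol}(Y)/8$, which gives both claims. ∎

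*Proof of Theorem 1.1.* Compute the family of Lemma 3.1, with $m=\lceil2\log n\rceil$. Its load $f_0=2^{-m}c_X$ satisfies $f_0\le1$ and $\sum f_0\ge0.8\nu$.

Split the tiles into $O(k)$ classes with sizes in $(s/2,s]$, for $s=1,2,4,\dots$. While $m\ge20h$, apply Lemma 4.1 to all classes in parallel and replace $m$ by $\lceil m/2\rceil$. There are $O(\log k)$ such phases. Together they change the load by at most $O(k\log k)2^{-h}\nu\le\nu/10$ in $\ell_1$ norm. In particular, the volume hypothesis of Lemma 4.1 holds throughout.

Let $f$ be the final load. Wherever $f>2$ we have $f\le2(f-f_0)$, so these nodes carry total load at most $\nu/5$. The other nodes carry at least $(0.8-0.1-0.2)\nu=\nu/2$. Thus Lemma 4.3 applies and returns a family $Y$.

Add $\bigcup_{x\in Y}\partial C_x$ to $S$. This set has at most $1600\varepsilon\nu$ nodes. Delete $\bigcup_{x\in Y}B_1(C_x)$ from the graph, and repeat the whole procedure on the remaining induced subgraph.

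Each iteration deletes at least a $1/64$ fraction of the remaining nodes. After $O(\log(1/\varepsilon))$ iterations at most $\varepsilon|V|$ nodes remain, and we add them to $S$. Summing a geometric series gives $|S|=O(\varepsilon|V|)$.

Consider a component of $G-S$ and the first iteration in which it meets a selected tile $C_x$. The component avoids $\partial C_x$, so it lies inside $C_x$ and has weak diameter at most $2R$. It can therefore be gathered in $O(R)$ rounds and split by ball growing into parts of strong diameter $O(R)$. This adds at most $\varepsilon|V|$ nodes to $S$ in total.

The runtime is $O(h^2R\log k\log(1/\varepsilon))$. Rescaling $\varepsilon$ proves the theorem. ∎

## 5 Thinning a Family of Tiles (Proof of Lemma 4.1)

We first elect a small set of leaders among the tiles. Each leader then tosses the coins for a group of nearby tiles. Both steps use the following derandomization tool.

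### 5.1 Seed Lists

An *agent* has a distinct name in $\{1,\dots,N\}$, is located at a node, and chooses a *seed* in $[0,1]$.

**Lemma 5.1 (Seed Lists).** *Consider a collection of at most $2^N$ configurations, each specifying a set of agents. Suppose that, in each configuration, every nonempty set $\Gamma$ of agents has a bad event $\mathcal B_\Gamma\subseteq[0,1]^\Gamma$ of measure at most $N^{-5|\Gamma|}$. Suppose also that $\mathcal B_\Gamma$ is determined by the part of the configuration within distance $r$ of $\Gamma$. Let $\mathcal F$ be a family of at most $2^N$ subsets of $[0,1]$, each of measure at least $1/2$.*

*Then a deterministic $O(r)$-round algorithm gives every agent a nonempty list of seeds such that:*

1. *every list meets every member of $\mathcal F$;*
2. *however the agents choose from their lists, no event $\mathcal B_\Gamma$ with $\Gamma$ inside a ball of radius $r$ occurs.*

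*Proof.* Draw a table of independent uniform seeds $\omega(g,j)$, with a row for each name $g$ and with $N^3$ columns. In a given configuration, a *witness* is a set of positions $\{(g,j_g):g\in\Gamma\}$ whose entries form a point of $\mathcal B_\Gamma$. The expected number of witnesses is at most
$$\sum_{i\ge1}N^iN^{3i}N^{-5i}\le1/2 .$$
Entries at different positions are independent. Hence $2N$ pairwise disjoint witnesses exist with probability at most $2^{-2N}$. Also, a given row has fewer than $N^3/4$ entries in a given member of $\mathcal F$ with probability at most $e^{-N^3/8}$.

By a union bound, some table avoids both failures for all configurations, rows and members of $\mathcal F$. We build this table into the algorithm. It does not depend on the input graph.

Every node $z$ now picks a maximal disjoint family among the witnesses whose agents lie in $B_r(z)$, and *bans* all their positions. The nodes do this simultaneously and without coordination. The list of an agent consists of the entries at the unbanned positions of its row.

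Each node bans at most $2N$ positions of any row, so a row loses at most $2Nn<N^3/4$ positions. Thus the lists are nonempty and satisfy the first claim. By maximality, every witness inside a ball of radius $r$ contains a banned position. This proves the second claim. ∎

Lemma 5.1 excludes only local failures. The following form of ball growing lets us pass to global statements.

**Lemma 5.2 (Localization).** *Let $w:V\to\mathbb Z_{\ge0}$ have total weight $w(V)\le N$, and let $\sigma,t\ge1$. The support of $w$ has nonempty subsets $W_1,W_2,\dots$, at pairwise distance more than $2\sigma$, such that each lies in a ball of radius $2\sigma(\log N)/t$ and $\sum_iw(W_i)\ge2^{-t}w(V)$.*

*Proof.* Pick a remaining node $z$ of the support. Counting only remaining nodes, take the least $j\ge0$ with $w(B_{2\sigma(j+1)}(z))\le2^tw(B_{2\sigma j}(z))$. Then $2^{tj}\le N$. Output the remaining support in the smaller ball, remove the larger ball, and repeat. All distances are measured in $G$. ∎

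### 5.2 Electing Leaders

The next lemma reduces the volume by a factor $2^\ell$. This is where we save time over $\ell$ steps of $R$ rounds each.

**Lemma 5.3 (Elimination).** *Let $Y$ be a family of tiles with sizes in $(s/2,s]$. Let $\ell$ be an integer with $\min\{h,k/h\}\le\ell\le\lceil k/h\rceil$, and put $\tau=\ell R\sqrt{(\log\Delta)/h}$. In $O(Rk/\ell+\tau)$ rounds one can deterministically compute $Y'\subseteq Y$ such that every tile of $Y$ is within distance $O(\tau)$ of a tile of $Y'$, and*
$$\operatorname{vol}(Y')\le\max\{2^{-\ell}\operatorname{vol}(Y),\ 2^{3\ell}\nu\}.$$

*Proof.* Write $c=c_Y$ and $\eta=2^{-3\ell}$. Note that $\ell=\Omega(k^{2/5})$ and $h\ell=O(k)$.

**A random walk on tiles.** From a tile $x$, pick a uniform node of $C_x$ and then a uniform tile of $Y$ containing it. The transition matrix is
$$Q(x,y)=\frac1{|C_x|}\sum_{v\in C_x\cap C_y}\frac1{c(v)},$$
and $|C_x|Q(x,y)$ is symmetric. Put $P=I+Q$, $\theta=\sqrt{k/h}/L$ and $\Lambda=5k\,e^{4k/h}$. We claim that every tile $x_0$ satisfies
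$$\sum_yP^h(x_0,y)\,e^{\theta d(x_0,y)}\le N(2\Lambda)^he^{2\theta R}.\tag{5}$$
Here and below, such sums range only over pairs of tiles in the same component.

Let $F=d(o(x_0),\cdot)$ on the component of $x_0$, and $F=0$ elsewhere. Let $a_x$ be the number that Definition 2.1 assigns to $x$ and $F$. Define $Q_\theta(x,y)=Q(x,y)e^{\theta(a_y-a_x)}$, and use the inner product $\langle f,g\rangle=\sum_x|C_x|f(x)g(x)$. Then
$$\langle f,Q_\theta g\rangle=\sum_{v:\,c(v)>0}\frac1{c(v)}\Big(\sum_{x:\,v\in C_x}f(x)e^{\theta(F(v)-a_x)}\Big)\Big(\sum_{y:\,v\in C_y}g(y)e^{-\theta(F(v)-a_y)}\Big).$$
Apply Cauchy–Schwarz to each inner sum, which has $c(v)$ terms, and then to the outer sum. The expression is at most
$$\Big(\sum_xf(x)^2\sum_{v\in C_x}e^{2\theta(F(v)-a_x)}\Big)^{1/2}\Big(\sum_yg(y)^2\sum_{v\in C_y}e^{-2\theta(F(v)-a_y)}\Big)^{1/2}\le\Lambda\|f\|\|g\| .$$
The last step uses (2) at $\pm2\theta$, which is allowed because $8p\theta^2=8\varepsilon/(5h)\le1$. Hence $Q_\theta$ has norm at most $\Lambda$, and
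$$\sum_yP^h(x_0,y)e^{\theta(a_y-a_{x_0})}=\big((I+Q_\theta)^h\mathbf 1\big)(x_0)\le(1+\Lambda)^h\sqrt{\operatorname{vol}(Y)} .$$
Since $d(x_0,y)\le a_y-a_{x_0}+2R$, this proves (5).

**Reliable samples.** The agents are the tiles of $Y$. Tile $x$ decodes its seed so that a uniform seed gives $D$ independent samples from $Q(x,\cdot)$, where
$$D=\big\lceil2^{3\ell}(2^{4\ell+1}+5)\ln N\big\rceil=2^{O(\ell)} .$$
Say that $x$ *misses* a set $T\subseteq Y$ if $Q(x,T)\ge\eta$ but no sample of $x$ lies in $T$. Let $\mathcal B_\Gamma$ be the event that some $T$ with $|T|\le2^{4\ell}|\Gamma|$ is missed by all tiles of $\Gamma$. This event is determined by the rows $Q(x,\cdot)$ for $x\in\Gamma$. Its probability is at most
$$(N+1)^{2^{4\ell}|\Gamma|}\,e^{-\eta D|\Gamma|}\le N^{-5|\Gamma|}.$$
Apply Lemma 5.1 with a sufficiently large $r=O(Rk/\ell)$ and with the family $\mathcal F$ specified below. We claim that, for any choice of seeds from the lists,
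$$\text{every }T\subseteq Y\text{ is missed by at most }\eta|T|\text{ tiles.}\tag{6}$$

To see this, let $w(v)$ count the tiles owned by $v$ that miss $T$. Lemma 5.2, with $\sigma=2R$ and $t=\ell$, gives sets $\Gamma_i$ of such tiles. Each lies in a ball of radius $r$, they are more than $4R$ apart, and $\sum_i|\Gamma_i|\ge2^{-\ell}w(V)$.

Let $T_i$ consist of the tiles of $T$ that intersect a tile of $\Gamma_i$. The sets $T_i$ are disjoint, and all tiles of $\Gamma_i$ miss $T_i$. As $\mathcal B_{\Gamma_i}$ does not occur, $|T_i|>2^{4\ell}|\Gamma_i|$. Summing gives $|T|\ge2^{3\ell}w(V)$, which is (6).

**Samples with short chains.** Every tile now chooses $h$ seeds from its list, one for each *layer* $j=1,\dots,h$. Let $H_j(x,\cdot)$ be the empirical distribution of the $D$ samples of $x$ in layer $j$, and let $P_j=I+H_j$. We fix the layers in order, using the potential
$$\Psi_j=\sum_{x,y}\big(P_1\cdots P_jP^{h-j}+P^{h-j}P_j\cdots P_1\big)(x,y)\,e^{\theta d(x,y)} .$$
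By (5), $\Psi_0\le2N^2(2\Lambda)^he^{2\theta R}$.

Given the earlier layers, we can write $\Psi_j=A_0+\sum_{u,u'}A(u,u')H_j(u,u')$ with nonnegative coefficients. Substituting $Q$ for $H_j$ gives $\Psi_{j-1}$. Tile $u$ chooses a seed with
$$\sum_{u'}A(u,u')H_j(u,u')\le2\sum_{u'}A(u,u')Q(u,u').\tag{7}$$
By Markov's inequality, the seeds satisfying (7) have measure at least $1/2$. This set of seeds is described by the graph, the tiles, the parameters, the earlier samples and the name of $u$, which take at most $N$ bits. We let $\mathcal F$ consist of all sets with such a description, over all possible values of the earlier samples. Then $\mathcal F$ does not depend on the seed table, and every list contains a suitable seed.

It follows that $\Psi_h\le2^h\Psi_0$. Every positive entry of $P_1\cdots P_h$ or $P_h\cdots P_1$ is at least $D^{-h}$. For such an entry $(x,y)$, we get
$$\theta\,d(x,y)\le h\ln(4D\Lambda)+\ln(2N^2)+2\theta R=O(k)+2\theta R .$$
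Since $k/\theta=L\sqrt{hk}$, we conclude that
$$(P_1\cdots P_h+P_h\cdots P_1)(x,y)>0\quad\Longrightarrow\quad d(x,y)=O\big(R\sqrt{h\log\Delta}\big).\tag{8}$$

To implement this choice, each tile first learns the graph and the tiles within distance $O(hR)$. To evaluate (7), tile $u$ additionally needs column $u$ of $P_1\cdots P_{j-1}$, and row $u'$ of $P_{j-1}\cdots P_1$ for every tile $u'$ intersecting it. Each tile keeps its own column and row up to date by one exchange with the intersecting tiles per layer. All layers are thus fixed in $O(hR)=O(Rk/\ell)$ rounds.

**The elimination process.** We first color the tiles as in [Kuh09]. Take the least prime $q\ge(\log N)/\eta$. Read the binary digits of the name of $x$ as the coefficients of a polynomial $f_x$ over $\mathbb F_q$. Two of these polynomials agree on at most an $\eta$ fraction of $\mathbb F_q$. So $x$ can pick $t\in\mathbb F_q$ with
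$$Q\big(x,\{y\ne x:f_y(t)=f_x(t)\}\big)\le\eta .$$
Its color is $(t,f_x(t))$, written with $b=O(\ell)$ bits. The other tiles of the same color have $Q(x,\cdot)$-measure at most $\eta$.

Initially all tiles are alive. We run steps $i=1,\dots,b$, using the layers $1,\dots,h$ cyclically. In step $i$, every live tile $x$ whose $i$-th color bit is $1$ has a *target set*. It consists of the live tiles whose $i$-th bit is $0$ and whose colors agree with that of $x$ in all later bits. If a sample of $x$ in the current layer lies in the target set, then $x$ dies and points to that sample. Let $Y'$ be the set of survivors.

**Runtime and distance.** If $\log\Delta\ge h$, we run the steps directly. This takes $O(bR)=O(\tau)$ rounds, and the pointers lead to a survivor within distance $2bR=O(\tau)$.

Otherwise $h^5=O(k^2h)$, so $h=O(\sqrt k)$ and $\ell=\Omega(h)$. Divide the steps into $O(\ell/h)$ epochs of $h$ steps, the last possibly shorter. The state of $x$ after an epoch depends only on the colors, samples and starting states of the tiles $y$ with $(P_h\cdots P_1)(x,y)>0$. By (8), $x$ can collect these and simulate the epoch in $O(R\sqrt{h\log\Delta})$ rounds.

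If $x$ dies during an epoch, the pointers lead to a tile $y$ that is alive at its end. The tiles along this chain die at strictly increasing times, so $(P_1\cdots P_h)(x,y)>0$, and (8) bounds $d(x,y)$. Summing over the epochs gives $O(\tau)$ for both the runtime and the distance.

**Volume.** We may assume $\operatorname{vol}(Y)\ge\nu/\eta$, as otherwise the claim is trivial. Let $\Sigma=\sum_{x,y\in Y'}|C_x|Q(x,y)$. By Cauchy–Schwarz,
$$\Sigma=\sum_{v:\,c(v)>0}\frac{c_{Y'}(v)^2}{c(v)}\ge\frac{\operatorname{vol}(Y')^2}{\operatorname{vol}(Y)} .$$
The terms with $x=y$ contribute at most $\nu\le\eta\operatorname{vol}(Y)$ to $\Sigma$. Pairs of distinct tiles with equal colors contribute at most $\eta\operatorname{vol}(Y)$.

For the other pairs, let $i$ be the last bit where the colors differ. By symmetry, at the cost of a factor $2$, we count only pairs in which this bit is $1$ for $x$. Then $y$ was in the target set $T$ of $x$ in step $i$. Since $x$ survived, either $Q(x,T)<\eta$ or $x$ missed $T$.

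The distinct target sets of step $i$ are disjoint. By (6), at most $\eta|Y|$ tiles missed their target sets in this step, and their volume is at most $\eta|Y|s\le2\eta\operatorname{vol}(Y)$. So each step contributes at most $3\eta\operatorname{vol}(Y)$. Altogether,
$$\Sigma\le(2+6b)\,\eta\operatorname{vol}(Y)\le2^{-2\ell}\operatorname{vol}(Y),$$
and hence $\operatorname{vol}(Y')\le2^{-\ell}\operatorname{vol}(Y)$. ∎

### 5.3 Sampling Within Groups

*Proof of Lemma 4.1.* Let $\ell=\min\{\lceil k/h\rceil,\lfloor m/20\rfloor\}$. Starting from $X$, apply Lemma 5.3 repeatedly, $\lceil m/\ell\rceil$ times. By (1), the number of rounds is
$$O\Big(\frac{Rmk}{\ell^2}+mR\sqrt{\frac{\log\Delta}h}\Big)=O\Big(h^2R+\frac{Rk}m\Big)=O(h^2R).$$
The surviving family $Z$ of *leaders* has volume at most $2^{3\ell}\nu$, so
$$s|Z|\le2\cdot2^{3m/20}\nu.\tag{9}$$
Each tile of $X$ joins the group of a nearest leader. Every node of the tile is then within distance $\sigma=O(mR\sqrt{(\log\Delta)/h})$ of the owner of that leader.

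**The random experiment.** The agents are now the leaders. A uniform seed encodes an independent coin for each tile in the group, which puts the tile into $X'$ with probability $2^{m'-m}$. Let $K'=2^{m'}$, $\mu(v)=2^{m'-m}c_X(v)$ and $\zeta=2^{-m/20}$. Define the *excess* of a node by
$$\operatorname{ex}(v)=\Big\lfloor\max\big\{|c_{X'}(v)-\mu(v)|-\zeta(K'+\mu(v)),\ 0\big\}\Big\rfloor\le c_X(v).$$
The variable $c_{X'}(v)$ is binomial with mean $\mu(v)$, so $\mathbb E\,e^{\pm\zeta(c_{X'}(v)-\mu(v))}\le e^{\zeta^2\mu(v)}$. Since $\zeta^2K'\ge2^{2m/5}\ge\ln2n$, we obtain
$$\mathbb E\,e^{\zeta\operatorname{ex}(v)}\le1+2e^{-\zeta^2K'}\le1+1/n .$$

We use Finner's inequality [Fin92]: if $f_v\ge0$ are functions of independent variables, and each variable affects at most $s$ of them, then $\mathbb E\prod_vf_v^{1/s}\le\prod_v(\mathbb Ef_v)^{1/s}$. Each coin affects at most $s$ nodes. Hence every fixed $W\subseteq V$ satisfies
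$$\mathbb E\exp\Big(\frac\zeta s\sum_{v\in W}\operatorname{ex}(v)\Big)\le e.\tag{10}$$

**Derandomization.** For a set $\Gamma$ of leaders, let $V_\Gamma$ consist of the nodes that lie in some tile of $X$, and only in tiles whose leaders are in $\Gamma$. Let $\mathcal B_\Gamma$ be the event
$$\sum_{v\in V_\Gamma}\operatorname{ex}(v)>\frac{6s\ln N}\zeta\,|\Gamma| .$$
It depends only on the seeds of $\Gamma$ and on the configuration within distance $O(\sigma)$ of $\Gamma$. By (10), its probability is at most $eN^{-6|\Gamma|}\le N^{-5|\Gamma|}$.

Apply Lemma 5.1 with $\mathcal F=\emptyset$ and a sufficiently large $r=O(\sigma k/m)$. By (1), $r=O(h^2R)$. Every leader takes the first seed of its list and informs its group. This defines $X'$.

**Error.** Apply Lemma 5.2 to $w=\operatorname{ex}$, with distance $\sigma$ and $t=m/20$. Let $\Gamma_i$ be the set of leaders of the tiles that meet $W_i$. These sets are nonempty and disjoint, each lies in a ball of radius $r$, and $W_i\subseteq V_{\Gamma_i}$. No event $\mathcal B_{\Gamma_i}$ occurs, so (9) gives
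$$\sum_v\operatorname{ex}(v)\le2^{m/20}\cdot\frac{6s\ln N}\zeta\,|Z|\le12\ln N\cdot2^{m/4}\nu .$$
Finally, $|c_{X'}(v)-\mu(v)|\le\zeta(K'+\mu(v))+1+\operatorname{ex}(v)$ and $\sum_v\mu(v)\le2K'\nu$. Summing over $v$ and dividing by $K'\ge2^{m/2}$, we get
$$\sum_v\big|2^{-m'}c_{X'}(v)-2^{-m}c_X(v)\big|\le\big(3\zeta+2^{-m/2}+12\ln N\cdot2^{-m/4}\big)\nu\le4\zeta\nu\le4\cdot2^{-h}\nu .\qquad∎$$

## 6 Edge Decompositions, Approximations, and Schedules

We reduce the edge version on arbitrary graphs to the node version on graphs of constant degree.

*Proof of Theorem 1.2.* We use the existence of expanders (see [HLW06]): there is a constant $d_0$ such that, for every $t$, some $t$-node graph of maximum degree at most $d_0$ has at least $|A|$ edges leaving each set $A$ of at most $t/2$ nodes.

Replace every non-isolated node $v$ by such a graph, its *cloud*, on the pairs $(v,e)$ with $e\ni v$. Join $(u,e)$ to $(v,e)$ for every edge $e=\{u,v\}$. The resulting graph $G'$ has $2|E|$ nodes and maximum degree at most $d_0+1$. It can be simulated on $G$ without overhead.

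Apply Theorem 1.1 to $G'$. Partition $G'$ into the components of $G'-S$ and the singletons of $S$. Only $O(\varepsilon|E|)$ edges of $G'$ join different parts. Assign each node $v$ to a part containing the largest share of its cloud, and let isolated nodes form their own clusters. The resulting clusters of $G$ have weak diameter $O(\log n/\varepsilon)$.

Call $(v,e)$ *stray* if it is outside the part assigned to $v$. Every other part contains at most half of the cloud of $v$. By expansion, the number of stray nodes is at most twice the number of cut edges inside clouds.

An edge of $G$ joins two clusters only if its copy in $G'$ is cut or has a stray endpoint. So there are $O(\varepsilon|E|)$ such edges. Ball growing inside each cluster makes the diameter bound strong and cuts at most $\varepsilon|E|$ further edges. Rescaling $\varepsilon$ completes the proof. ∎

**Observation 6.1.** *On graphs of known arboricity at most $\lambda$, Theorem 1.1 holds with $\Delta$ replaced by $\lceil4\lambda/\varepsilon\rceil$.*

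*Proof.* At most $\varepsilon|V|/2$ nodes have degree above $4\lambda/\varepsilon$. Put them into $S$, and apply the theorem to the rest with parameter $\varepsilon/2$. ∎

*Proof of Corollary 1.3.* For maximum cut, apply Theorem 1.2 with parameter $\varepsilon/2$ and solve each cluster optimally. This loses at most $\varepsilon|E|/2$ edges, and the optimum is at least $|E|/2$.

For vertex cover, first compute a $3$-approximate cover $A$ deterministically in $O(\log\Delta)$ rounds [BCS17]. Apply Theorem 1.1 with parameter $\varepsilon/3$ to $G^2[A]$, which has degree at most $\Delta^2$. The size of $S$ is at most $\varepsilon$ times the optimum.

Of any two consecutive nodes on a path, at least one is in $A$. So the $A$-nodes of a component of $G-S$ lie in one component of $G^2[A]-S$, and the components of $G-S$ have weak diameter $O(\log n/\varepsilon)$. Output $S$ together with an optimal cover of each component.

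For independent set, the optimum is at least $|V|/(2\lambda)$. Apply Observation 6.1 with parameter $\varepsilon/(2\lambda)$ and solve each component of $G-S$ optimally. ∎

We recall the terms used in Corollary 1.4 from [CMRT21]. A *$t$-batch schedule* is a sequence of $t+1$ vertex covers from $\alpha$ to $\beta$, in which consecutive covers differ by an independent set. It is *monotone* if no node changes twice. With $M=\max\{|\alpha|,|\beta|\}$, it is a *$(\gamma,c)$-approximation* if the union of two consecutive covers never has more than $\gamma M+c$ nodes.

*Proof of Corollary 1.4.* Suppose we are given a set $S\subseteq\alpha\oplus\beta$ such that the components of $G[\alpha\oplus\beta]-S$ have diameter at most $r$. Under the hypothesis of the corollary, Lemma C.2 and Theorem 4.4 of [CMRT21] give the following for any $\delta>0$. In $O(r+\log^*(n)/\delta)$ rounds, one can compute a $(2t+2)$-batch schedule of cost at most
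$$\gamma M+|S|+c\max\{1,2\delta M\}.$$
Take $\delta=\varepsilon/(2+2c)$. Observation 6.1 provides such a set with $|S|\le2\delta M$ and $r=O(\log n)$ in $\tilde O(\log^{9/5}n)$ rounds. The cost is then at most $(\gamma+\varepsilon)M+c$. ∎
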